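# The oblique derivative problem for the Monge–Ampère equation and Gauss curvature flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the oblique derivative problem for the Monge–Ampère equation on uniformly convex domains, in every dimension and for every smooth oblique vector field. A smooth solution of $\det D^2u=e^cf(x,Du)$, $D_\beta u=\varphi$ exists for some constant $c$ if and only if some strictly convex function $v$ satisfies $D_\beta v\le\varphi$. In dimensions $n\ge3$ this was known only for $\beta$ close to the normal in $C^1$. The result also holds for nonlinear oblique conditions that are convex in the gradient. The corresponding flows, including the flow by any positive power of the Gauss curvature, converge exponentially to translating solutions. We also solve the oblique problem for the $\sigma_2$ equation on every strictly mean convex domain, with no subsolution hypothesis.

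## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$, $n\ge2$, is a bounded connected domain with smooth boundary and **outer** unit normal $\nu$. All data are $C^\infty$. A vector field $\beta$ on $\partial\Omega$ is *oblique* if $\beta\cdot\nu>0$. A function is *strictly convex* if its Hessian is positive definite on $\overline\Omega$.

### Previous results

Lions, Trudinger and Urbas [LTU] solved the Neumann problem for the Monge–Ampère equation on uniformly convex domains in 1986. Their second derivative estimate requires $\beta=\nu$. Urbas [U87] observed in 1987 that their method did not appear to extend to other vector fields. To my knowledge, the best results since then are the following.

* For $n=2$, Urbas [U87, U95] proved existence under structure conditions. Jian and Tu [JT] proved global $C^{2,\alpha}$ regularity for general linear oblique conditions.
* For $n\ge3$, Urbas [U98] treated vector fields with $\|\beta-\nu\|_{C^1}$ small. Other results need additional structure, such as strong monotonicity of the boundary condition in $u$ or uniform convexity in $Du$. See Wang [W], Urbas [U98], S.-Y. Li [Li], and Jiang and Trudinger [JiT].
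* For $n\ge3$ and general $\beta$, Jian and Tu [JT] proved boundary $C^{2,\alpha}$ regularity *assuming* a quadratic upper bound for the solution along the boundary. Some hypothesis is needed, because Pogorelov's singular solutions satisfy smooth oblique conditions [W, JT].
* Schnürer and Schwetlick [SS] proved that the logarithmic Gauss curvature flow converges to a translating solution when $\|\beta-\nu\|_{C^1}$ is small. They observed an exponential rate numerically.

### New results

Call a smooth function $G(x,z,p)$ on $\overline\Omega\times\mathbb R\times\mathbb R^n$ a *convex oblique operator* if
$$G_p\cdot\nu>0,\qquad G_{pp}\ge0,\qquad G_z\ge0\qquad\text{for }x\in\partial\Omega .$$
The main example is $G=\beta\cdot p+\gamma z-\varphi$, where $\beta$ is **any** oblique vector field and $\gamma\ge0$.

**Theorem 1.** *Let $\Omega$ be uniformly convex, let $G=G(x,p)$ be a convex oblique operator, and let $f(x,p)>0$. The following are equivalent.*

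*(a) There is a smooth strictly convex $v$ with $G(x,Dv)\le0$ on $\partial\Omega$.*

*(b) There are $c\in\mathbb R$ and a strictly convex $u\in C^\infty(\overline\Omega)$ with*
$$\det D^2u=e^cf(x,Du)\ \text{ in }\Omega,\qquad G(x,Du)=0\ \text{ on }\partial\Omega .$$

*The constant $c$ is unique, and $u$ is unique up to an additive constant.*

For example, the problem with $D_\beta u=\varphi$ is solvable for every oblique $\beta$ and every $\varphi>0$.

For the flows, let $J\subset\mathbb R$ be an open interval. Let $h(x,p,r)$ be smooth on $\overline\Omega\times\mathbb R^n\times J$, with $h_r>0$ and $h(x,p,J)=\mathbb R$. Consider
$$\log\det D^2u=h(x,Du,u_t)\ \text{ in }\Omega,\qquad G(x,Du)=0\ \text{ on }\partial\Omega,\qquad u(\cdot,0)=u_0. \tag{1.1}$$
The flow of [SS] is the case $h=r+\log f(x,p)$. Motion of the graph with normal speed $K^\alpha$, where $K$ is the Gauss curvature and $\alpha>0$, is the case
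$$J=(0,\infty),\qquad h=\frac{n+2}2\log(1+|p|^2)+\frac1\alpha\log\frac r{\sqrt{1+|p|^2}} .$$

**Theorem 2.** *Let $\Omega$ and $G$ be as in Theorem 1. Let $u_0$ be smooth and strictly convex, with $G(x,Du_0)=0$ on $\partial\Omega$. Then (1.1) has a unique strictly convex solution*
$$u\in C^{2,1}(\overline\Omega\times[0,\infty))\cap C^\infty(\overline\Omega\times(0,\infty)).$$
*There is a smooth strictly convex translating solution $U(x)+ct$ such that $u(\cdot,t)-ct\to U$ exponentially in every $C^k(\overline\Omega)$. The speed $c$ is independent of $u_0$, and so is $U$ up to an additive constant.*

There is also a necessary and sufficient condition when the data depend on $u$.

**Theorem 3.** *Let $\Omega$ be uniformly convex and let $G$ be a convex oblique operator with $G_z>0$. Let $f(x,z,p)>0$ satisfy $f_z\ge0$. The problem*
$$\det D^2u=f(x,u,Du)\ \text{ in }\Omega,\qquad G(x,u,Du)=0\ \text{ on }\partial\Omega \tag{1.2}$$
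*has a strictly convex solution in $C^\infty(\overline\Omega)$, necessarily unique, if and only if there are smooth strictly convex $\underline u,\overline u,v$ such that*
$$\det D^2\underline u\ge f(x,\underline u,D\underline u),\qquad \det D^2\overline u\le f(x,\overline u,D\overline u)\qquad\text{in }\Omega,$$
$$G(x,\underline u,D\underline u)=0,\qquad G(x,\overline u,Dv)\le0\le G(x,\overline u,D\overline u)\qquad\text{on }\partial\Omega .$$
*In particular, for every oblique $\beta$ and every $\gamma>0$, the Robin problem $\det D^2u=f(x)$, $D_\beta u+\gamma u=\varphi$ has a smooth solution if*
$$\min f^{1/n}>C(\Omega,\beta,\gamma)\operatorname{osc}(\varphi/\gamma).$$

The last result concerns the Hessian equations $\sigma_k(D^2u)=f$. A function is *admissible* if $\sigma_j(D^2u)>0$ for $1\le j\le k$. The Dirichlet problem is solvable on all strictly $(k-1)$-convex domains [CNS]. Ma and Qiu [MQ] solved the problem with $u_\nu+u=\varphi$ on uniformly convex domains. For results under subsolution hypotheses see [Guo] and its references.

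Chen and Zhang [CZ, Remark 1.6] record as open whether this problem is solvable on nonconvex strictly $(k-1)$-convex domains. Counterexamples for $3\le k\le n-2$ appeared recently [N, Example 5.1]. We show that the answer for $k=2$ is positive, even for arbitrary oblique fields.

**Theorem 4.** *Suppose that $\partial\Omega$ has positive mean curvature. Let $\beta$ be oblique, $f(x)>0$, $\gamma(x)>0$, and let $\varphi$ be arbitrary. Then*
$$\sigma_2(D^2u)=f\ \text{ in }\Omega,\qquad D_\beta u+\gamma u=\varphi\ \text{ on }\partial\Omega \tag{1.3}$$
*has a unique admissible solution $u\in C^\infty(\overline\Omega)$. There is also a unique constant $c$ for which the equation has a smooth admissible solution with $D_\beta u=\varphi+c$. That solution is unique up to an additive constant.*

### Method

An oblique condition controls $D_\beta u_{\tau\tau}$ only for directions $\tau$ tangent to $\partial\Omega$. Pogorelov's interior computation is normally made in the direction of the largest eigenvalue of $D^2u$. When $\beta$ is far from $\nu$, these directions are far apart.

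Lemma 8 removes this conflict. It shows that $\log D^2u(X,X)$ satisfies Pogorelov's differential inequality for an *arbitrary vector field* $X$, wherever $D^2u(X,X)$ is comparable to $\Delta u$. We then maximize over a fixed finite family of vector fields, in which the tangential ones have a large weight.

Two other ingredients are borrowed. The weight built from $v-u$ comes from [U98, SS], and the sublinear bound (3.6) comes from [U97].

Theorems 1–3 use only the theory of uniformly elliptic and parabolic equations as outside input. Theorem 4 also uses the recent interior estimate of Li and Wu [LW]. We do not treat boundary conditions that are nonconvex in $Du$, such as the contact angle condition for convex graphs. The question of Chen and Zhang for $k=n-1\ge3$ is not settled here.

## 2. Preliminaries

For vectors $Y,Z$ we write $w_Y=Y\cdot Dw$ and $u_{YZ}=u_{ij}Y^iZ^j$. Repeated indices are summed. The letters $C$ and $c_0$ denote large and small positive constants that may change from line to line.

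If $\Omega$ is uniformly convex, fix a smooth strictly convex $\rho$ with
$$\rho<0\ \text{ in }\Omega,\qquad \rho=0\ \text{ and }\ D\rho=\nu\ \text{ on }\partial\Omega.$$
If $\partial\Omega$ only has positive mean curvature, there is such a $\rho$ that is admissible for $\sigma_2$ [CNS]. In both cases one can take a regularized maximum of $-d+\mu d^2$, where $d=\operatorname{dist}(\cdot,\partial\Omega)$, and $\varepsilon(|x|^2-C)$.

The first lemma is a one-sided form of the "ice-cream cone estimate" of [SS]; see also [JT].

**Lemma 5.** *Let $\Omega$ be convex and let $u\in C^1(\overline\Omega)$ be convex. Suppose that $u_\beta\le C_0$ on $\partial\Omega$, where $|\beta|=1$ and $\beta\cdot\nu\ge\theta>0$. Then $|Du|\le C(\Omega,\theta)C_0$.*

*Proof.* The function $u$ attains its maximum at a boundary point. There $Du=|Du|\nu$, so $|Du|\le C_0/\theta$ at that point. Convexity gives $\operatorname{osc}u\le C_0\operatorname{diam}\Omega/\theta$.

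By convexity, $|Du|$ also attains its maximum at some $x_0\in\partial\Omega$. Write $Du(x_0)=|Du(x_0)|e$ with $|e|=1$. Let $r$ be a uniform interior ball radius for $\Omega$. Then $x_0-r\nu+re\in\overline\Omega$, so
$$\operatorname{osc}u\ge r|Du(x_0)|(1-e\cdot\nu)=\tfrac r2|Du(x_0)|\,|e-\nu|^2 .$$
This proves the bound if $|e-\nu|\ge\theta/2$. Otherwise $\beta\cdot e\ge\theta/2$, and $|Du(x_0)|\le2C_0/\theta$. ∎

If $G$ is a convex oblique operator and $G(x,u,Du)=0$, then
$$G_p(x,u,0)\cdot Du\le-G(x,u,0).$$
So Lemma 5 bounds $|Du|$ whenever $u$ is bounded or $G$ is independent of $z$.

**Lemma 6.** *Let $\Omega$ be uniformly convex and let $G$ be a convex oblique operator. Let $v$ be smooth with $G(x,v,Dv)<0$ on $\partial\Omega$. For every $\eta>0$ there is a smooth $u_0$ such that $G(x,u_0,Du_0)=0$ on $\partial\Omega$ and $D^2u_0\ge D^2v-\eta I$.*

*Proof.* For $x\in\partial\Omega$, the function $s\mapsto G(x,v,Dv+s\nu)$ is convex, has positive derivative, and is negative at $0$. It therefore has a unique zero $a(x)>0$, which is smooth in $x$. Extend $a$ to a smooth positive function on $\overline\Omega$ and put
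$$u_0=v+\varepsilon a\,(e^{\rho/\varepsilon}-1).$$
On $\partial\Omega$ we have $u_0=v$ and $Du_0=Dv+a\nu$. In $\Omega$,
$$D^2(u_0-v)=e^{\rho/\varepsilon}\Big(aD^2\rho+\frac a\varepsilon D\rho\otimes D\rho+Da\otimes D\rho+D\rho\otimes Da\Big)+O(\varepsilon).$$
Completing the square shows that this is at least $-C\varepsilon I$. ∎

## 3. The second derivative estimate

In this section $\Omega$ is uniformly convex and $G$ is a convex oblique operator. The function $h(x,z,p,r)$ is smooth on $\overline\Omega\times\mathbb R\times\mathbb R^n\times J$, with $h_r>0$ and $h_z\ge0$.

**Proposition 7.** *Let $u\in C^\infty(\overline\Omega\times[0,T])$ be a strictly convex solution of*
$$\log\det D^2u=h(x,u,Du,u_t)\ \text{ in }\Omega,\qquad G(x,u,Du)=0\ \text{ on }\partial\Omega .$$
*Assume the following.*

*(i) $|Du|\le R$, and $u_t$ takes values in a compact set $J_0\subset J$. If $h$ or $G$ depends on $z$, then also $|u|\le R$.*

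*(ii) There are a smooth $v(x)$ and $\delta>0$ with $D^2v\ge\delta I$ in $\Omega$ and $G(x,u,Dv)\le-\delta$ on $\partial\Omega\times[0,T]$.*

*Then $C^{-1}I\le D^2u\le CI$. The constant depends only on $\Omega,h,G,R,J_0,v,\delta$ and $\sup|D^2u(\cdot,0)|$. If $u$ is independent of $t$, the last dependence can be omitted.*

If $u$ is independent of $t$, all maximum principles below are applied on $\overline\Omega$, and the case $t=0$ does not arise.

### 3.1. Basic identities

Let $(u^{ij})=(D^2u)^{-1}$, and put
$$\mathcal F=\operatorname{tr}(u^{ij}),\qquad Lw=u^{ij}w_{ij}-h_{p_i}w_i-h_rw_t,\qquad \mathcal E=u^{ij}u_{ti}u_{tj}.$$
By (i), $c_0\le\det D^2u\le C$. Hence $\mathcal F\ge c_0$ and $\Delta u\ge c_0$, and it suffices to bound
$$M=1+\max\Delta u.$$

Differentiating the equation gives $Lu_k=O(1)$ and $Lu_t=h_zu_t$. Consequently, for any fixed smooth $\Psi$,
$$L[\Psi(x,u,Du)]=\Psi_{p_kp_l}u_{kl}+O(\mathcal F),\qquad L(u_t^2)\ge2\mathcal E. \tag{3.1}$$

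On $\partial\Omega$ put $b=G_p(x,u,Du)$. Then $|b|\le C$ and $b\cdot\nu\ge c_0$. Differentiating the boundary condition in a unit tangent direction $\tau$, and in time, gives
$$|u_{b\tau}|\le C,\qquad (u_t^2)_b=-2G_zu_t^2\le0. \tag{3.2}$$

Every vector $Y$ can be written as $Y=Y'+\frac{Y\cdot\nu}{b\cdot\nu}b$, where $Y'$ is tangent and $|Y'|\le C|Y|$. Therefore
$$u_{bY}=\frac{Y\cdot\nu}{b\cdot\nu}\,u_{bb}+O(|Y|)\qquad\text{on }\partial\Omega. \tag{3.3}$$
Let $\Theta$ be the trace of $D^2u$ on the tangent space of $\partial\Omega$. Since $D^2u>0$, the same decomposition gives a constant $C_1$ with
$$\Delta u\le C_1(\Theta+u_{bb})\qquad\text{on }\partial\Omega. \tag{3.4}$$

Put $H=|Du-RD\rho|^2$. Apply (3.1), and apply (3.3) with $Y=Du-R\nu$, for which $Y\cdot\nu\le0$. This gives
$$LH\ge2\Delta u-C\mathcal F\ \text{ in }\Omega,\qquad H_b\le C\ \text{ on }\partial\Omega. \tag{3.5}$$

### 3.2. The double oblique derivative

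We claim that
$$u_{bb}\le CM^\vartheta\ \text{ on }\partial\Omega,\qquad\text{where }\vartheta=\frac{n-2}{n-1}<1. \tag{3.6}$$

The upper bound on the determinant gives $\Delta u\le C\mathcal F^{n-1}$. Hence $\Delta u\le CM^\vartheta\mathcal F$. By (3.1), the function $\mathcal G=G(x,u,Du)$ satisfies $L\mathcal G\le CM^\vartheta\mathcal F$.

Consider $\psi=\rho+\mu\rho^2$ in the collar $\{-1/(4\mu)<\rho<0\}$, where $\mu$ is large. In this collar $|D\rho|\ge\frac12$, $\psi\le\frac34\rho$, $|D\psi|\le C$, and
$$D^2\psi\ge2c_0I+2\mu D\rho\otimes D\rho.$$
The constants do not depend on $\mu$. By the arithmetic–geometric mean inequality we can fix $\mu$ so large that
$$L\psi\ge c_0\mathcal F+n\Big(\frac{\det(c_0I+2\mu D\rho\otimes D\rho)}{\det D^2u}\Big)^{1/n}-C\ge c_0\mathcal F .$$

The function $\mathcal G$ is bounded, vanishes on $\partial\Omega$, and satisfies $|\mathcal G|\le C|\rho|$ at $t=0$. Take $A=C'M^\vartheta$ with $C'$ large. Then $L(\mathcal G-A\psi)\le0$ in the collar, and $\mathcal G-A\psi\ge0$ on its parabolic boundary. Thus $\mathcal G-A\psi\ge0$, with equality on $\partial\Omega$. It follows that $\mathcal G_b\le A\,b\cdot\nu$ there. Since $\mathcal G_b=u_{bb}+O(1)$, this proves (3.6).

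### 3.3. Pogorelov's inequality along a vector field

**Lemma 8.** *Let $X(x)$ be a smooth vector field and let $w=u_{kl}X^kX^l$. At every point where $w\ge\Delta u/n$,*
$$L\log w\ge-C(\mathcal F+\Delta u+\mathcal E),$$
*where $C$ may also depend on $\|X\|_{C^2}$.*

*Proof.* We measure tensors in the metric $D^2u$. Thus $\langle P,E\rangle=u^{ia}u^{jb}P_{ij}E_{ab}$ for two-tensors, and $\|\zeta\|^2=u^{ij}\zeta_i\zeta_j$ for covectors. Write $X^k_j=\partial_jX^k$, and put
$$P_{ij}=u_{ijk}X^k,\qquad E_{ij}=u_{ik}X^k_j,\qquad B=P+E+E^{T}.$$
The symmetric tensor $B$ is the Lie derivative of $D^2u$ along $X$.

Differentiating the equation twice gives
$$(Lu_{kl})X^kX^l\ge\|P\|^2-C\big((\Delta u)^2+(X\cdot Du_t)^2\big).$$
By Cauchy–Schwarz, $(X\cdot Du_t)^2\le w\,\mathcal E$. The product rule gives
$$
\begin{aligned}
Lw&=(Lu_{kl})X^kX^l+4u^{ij}u_{kli}X^k_jX^l+2u^{ij}u_{kl}X^k_iX^l_j+2u_{kl}X^l\,LX^k\\
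&=(Lu_{kl})X^kX^l+4\langle P,E\rangle+2\|E\|^2+O(\mathcal F\Delta u).
\end{aligned}
$$
On the other hand,
$$\|B\|^2=\|P\|^2+4\langle P,E\rangle+2\|E\|^2+2\langle E,E^T\rangle .$$
In the last term the Hessian cancels:
$$\langle E,E^T\rangle=u^{ia}u^{jb}u_{ik}X^k_j\,u_{bl}X^l_a=X^a_jX^j_a=O(1).$$
Since $c_0\le\Delta u\le nw$, we obtain
$$Lw\ge\|B\|^2-Cw(\mathcal F+\Delta u+\mathcal E). \tag{3.7}$$

Next,
$$w_i=P_{il}X^l+2E_{li}X^l=B_{il}X^l+\zeta_i,\qquad \zeta_i=(E_{li}-E_{il})X^l .$$
Antisymmetry gives $\zeta(X)=0$. The components of $\zeta$ are $O(\Delta u)$, so $\|\zeta\|^2\le C\mathcal Fw^2$.

Choose a $D^2u$-orthonormal basis $\xi_1,\dots,\xi_n$ with $\xi_1=X/\sqrt w$. Because $\zeta(\xi_1)=0$,
$$
\begin{aligned}
\|Dw\|^2&=wB(\xi_1,\xi_1)^2+\sum_{a>1}\big(\sqrt w\,B(\xi_1,\xi_a)+\zeta(\xi_a)\big)^2\\
&\le w\Big(B(\xi_1,\xi_1)^2+2\sum_{a>1}B(\xi_1,\xi_a)^2\Big)+2\|\zeta\|^2\\
&\le w\|B\|^2+C\mathcal Fw^2 .
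\end{aligned}
$$
Insert this and (3.7) in $L\log w=Lw/w-\|Dw\|^2/w^2$. The terms $\|B\|^2/w$ cancel, and the lemma follows. ∎

### 3.4. Proof of Proposition 7

Fix $\Lambda$ with $\Lambda^2=2nC_1$, where $C_1$ is the constant in (3.4). Let $\mathcal X$ consist of the $2n$ vector fields
$$e_j\quad\text{and}\quad Y_j=\Lambda(e_j-\rho_jD\rho),\qquad j=1,\dots,n,$$
where $e_j$ are the coordinate fields. On $\partial\Omega$ the $Y_j$ are tangent, and $\sum_ju_{Y_jY_j}=\Lambda^2\Theta$.

Fix $x_*\in\Omega$ and put $S=v(x)-u(x,t)+u(x_*,t)$. By (i), $S$ is bounded. By (ii) and the convexity of $G$ in $p$,
$$LS\ge\delta\mathcal F-C\ \text{ in }\Omega,\qquad S_b\le G(x,u,Dv)-G(x,u,Du)\le-\delta\ \text{ on }\partial\Omega. \tag{3.8}$$

Let $\Phi=a(H+u_t^2)+AS$. We shall choose first $a$ and then $A$ large. Until they are fixed, $C$ is independent of them.

Take a point $(x,t)$ and a field $X\in\mathcal X$ at which $e^\Phi u_{XX}$ is maximal. Put $w=u_{XX}$ and $Q=\log w+\Phi$. Since $\mathcal X$ contains the coordinate fields, $w\ge\Delta u/n$ at this point. If $t=0$, then $\Delta u\le C$ there. Otherwise there are three cases.

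*Case 1: $x\in\Omega$.* By Lemma 8, (3.1), (3.5) and (3.8),
$$0\ge LQ\ge(2a-C)(\Delta u+\mathcal E)+(A\delta-Ca-C)\mathcal F-CA .$$
Fix $a$ with $2a-C\ge1$, and require $A\delta\ge Ca+C$. Then $\Delta u\le CA$.

*Case 2: $x\in\partial\Omega$ and $X=Y_j$.* The field $X$ is tangent to $\partial\Omega$, so we may apply it twice to the boundary condition. This gives
$$b^ku_{klm}X^lX^m+G_{p_ip_k}(D^2u\,X)_i(D^2u\,X)_k=O(\Delta u).$$
The second term is nonnegative. Hence $w_b\le C\Delta u\le Cw$. By (3.2), (3.5) and (3.8),
$$Q_b\le C+Ca-A\delta<0$$
once $A$ is large. But $b$ points outward, so $Q_b\ge0$ at a maximum. This case does not occur.

*Case 3: $x\in\partial\Omega$ and $X=e_j$.* Maximality gives
$$\frac{\Lambda^2\Theta}n\le\max_iu_{Y_iY_i}\le w\le\Delta u,$$
that is, $C_1\Theta\le\frac12\Delta u$. By (3.4) and (3.6), $\Delta u\le2C_1u_{bb}\le CM^\vartheta$.

In every case $w\le C\Delta u\le CM^\vartheta$ at the maximum point. Since $\Phi$ is bounded, $M\le CM^\vartheta$. As $\vartheta<1$, this bounds $M$. ∎

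### 3.5. Higher derivatives

The speed $u_t$ need not be a concave function of $D^2u$, so we work on time slices. We use the following estimate of Li and Zhang [LZ].

> Let $F$ be concave and uniformly elliptic, with $F(0)=0$. Suppose that $F(D^2u)=f$ in $\Omega\cap B_1$ and $u_\beta=g$ on $\partial\Omega\cap B_1$, where the boundary and the oblique field $\beta$ are smooth. For all sufficiently small $\alpha>0$,
> $$\|u\|_{C^{2,\alpha}(\overline\Omega\cap B_{1/2})}\le C\big(\|u\|_{L^\infty}+\|f\|_{C^\alpha}+\|g\|_{C^{1,\alpha}}\big).$$
> The constant depends only on $n$, $\alpha$, the ellipticity and obliqueness constants, and norms of $\beta$ and the boundary.

**Corollary 9.** *In Proposition 7, for each $t_0>0$, every derivative of $u$ of positive order is bounded on $\overline\Omega\times[t_0,T]$, independently of $T$.*

*Proof.* By Proposition 7, $u_t$ is a bounded solution of a linear uniformly parabolic equation with bounded coefficients and a uniformly oblique boundary condition. The Krylov–Safonov estimate for such problems [Lie, Chapter VII] bounds a Hölder norm of $u_t$ for $t\ge t_0/2$.

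On each of these time slices, $\log\det D^2u$ is therefore bounded in $C^\alpha$. On the set $C^{-1}I\le D^2u\le CI$, the function $\log\det$ is the infimum of its tangent planes at points of that set. This infimum is a concave uniformly elliptic operator.

Fix a slice and a point $x_0\in\partial\Omega$. In $B_r(x_0)$ write the boundary condition as
$$b(x_0)\cdot Du=g,\qquad g:=b(x_0)\cdot Du-G(x,u,Du).$$
Since $b$ is Lipschitz, $b(x_0)$ is oblique there for small $r$, and $\|g\|_{C^{1,\alpha}}\le C+Cr[D^2u]_{\alpha;\Omega}$. The quoted estimate, rescaled to $B_r(x_0)$, gives
$$[D^2u]_{\alpha;\Omega\cap B_{r/2}(x_0)}\le C(r)+Cr[D^2u]_{\alpha;\Omega}.$$
Combine this with the interior $C^{2,\alpha}$ estimate for concave equations, and choose $r$ small. We obtain $[D^2u]_{\alpha;\Omega}\le C$.

Interpolation with the bound on $u_t$ shows that $D^2u$ is Hölder continuous in time as well. Linear parabolic Schauder estimates give the higher derivatives. ∎

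## 4. Proofs of Theorems 1–3

**Proof of Theorem 2.** The equation can be solved for $u_t$, and it is parabolic on strictly convex functions. The initial datum satisfies the boundary condition. Linear theory and the inverse function theorem give a short-time solution in $C^{2+\alpha,1+\alpha/2}$ that is smooth for $t>0$; see [Lie, SS]. Uniqueness follows from the maximum principle.

Restart the flow at a small time $t_0>0$. The function $q=u_t$ satisfies
$$Lq=0\ \text{ in }\Omega,\qquad q_b=0\ \text{ on }\partial\Omega. \tag{4.1}$$
Thus $\max q(\cdot,t)$ is nonincreasing and $\min q(\cdot,t)$ is nondecreasing. In particular, $u_t$ stays in a compact subset of $J$. Lemma 5 bounds $Du$.

For small $\varepsilon>0$, the function $v=u_0-\varepsilon\rho$ is strictly convex, and obliqueness gives $G(x,Dv)<0$ on $\partial\Omega$. Proposition 7 and Corollary 9 now give uniform estimates. The solution therefore exists for all time.

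We claim that there is $\kappa<1$ such that
$$\operatorname{osc}q(\cdot,t+1)\le\kappa\operatorname{osc}q(\cdot,t)\qquad\text{for all }t\ge1. \tag{4.2}$$
Otherwise there are $t_j\ge1$ such that the functions
$$q_j(x,s)=\frac{q(x,t_j+s)-\min q(\cdot,t_j)}{\operatorname{osc}q(\cdot,t_j)},$$
which take values in $[0,1]$ for $s\ge0$, satisfy $\operatorname{osc}q_j(\cdot,1)\to1$.

The coefficients in (4.1) are bounded in every $C^k$. By Schauder estimates, a subsequence converges smoothly on compact subsets of $\overline\Omega\times(0,\infty)$ to a solution of a problem of the same form. The limit takes values in $[0,1]$ and attains both $0$ and $1$ at $s=1$. This contradicts the strong maximum principle and Hopf's lemma, and proves (4.2).

By (4.2) and the monotonicity of $\max q$ and $\min q$, the function $u_t$ converges exponentially to a constant $c\in J$. Hence $u-ct$ converges uniformly and exponentially to a function $U$. Interpolation with the uniform derivative bounds gives exponential convergence in every $C^k$. The limit is strictly convex and satisfies
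$$\log\det D^2U=h(x,DU,c)\ \text{ in }\Omega,\qquad G(x,DU)=0\ \text{ on }\partial\Omega. \tag{4.3}$$

Finally, let $(c_1,U_1)$ and $(c_2,U_2)$ solve (4.3), with $c_1\ge c_2$. The difference $W=U_1-U_2$ satisfies a homogeneous linear oblique condition and a uniformly elliptic equation
$$a^{ij}W_{ij}+a^iW_i=h(x,DU_1,c_1)-h(x,DU_1,c_2)\ge0.$$
By the strong maximum principle and Hopf's lemma, $W$ is constant. Then $c_1=c_2$. ∎

**Proof of Theorem 1.** If (b) holds, take $v=u$. Suppose that (a) holds. Replacing $v$ by $v-\varepsilon\rho$ makes the boundary inequality strict. Lemma 6 then gives a strictly convex $u_0$ with $G(x,Du_0)=0$. Apply Theorem 2 with $h=r+\log f$. Its limit solves (4.3), which is (b). Uniqueness was proved above. ∎

**Proof of Theorem 3.** If $u$ is a solution, take $\underline u=\overline u=v=u$.

For the converse we use the comparison principle. The difference $W$ of a strictly convex subsolution and a strictly convex supersolution satisfies linear inequalities
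$$a^{ij}W_{ij}+a^iW_i-a^0W\ge0\ \text{ in }\Omega,\qquad W_{\tilde b}+\tilde\gamma W\le0\ \text{ on }\partial\Omega,$$
with $(a^{ij})>0$, $a^0\ge0$, $\tilde b$ oblique and $\tilde\gamma>0$. Hence $W\le0$. This also proves uniqueness.

Put $\theta=\log\det D^2\underline u-\log f(x,\underline u,D\underline u)\ge0$. For $s\in[0,1]$, consider (1.2) with $f$ replaced by $e^{(1-s)\theta}f$. At $s=0$ it is solved by $\underline u$. The set of $s$ for which a solution $u^s$ exists is open, because $f_z\ge0$ and $G_z>0$ make the linearized problem invertible.

Comparison gives $\underline u\le u^s\le\overline u$, and Lemma 5 bounds $Du^s$. Fix $\varepsilon>0$ so small that $v-\varepsilon\rho$ is strictly convex. On $\partial\Omega$,
$$G(x,u^s,Dv-\varepsilon\nu)\le G(x,\overline u,Dv-\varepsilon\nu)\le-\delta$$
for some $\delta>0$ independent of $s$. Apply Proposition 7 and Corollary 9 to the stationary solution $u^s$, with $h=r+\log f+(1-s)\theta$. The estimates are uniform in $s$. So the set is closed and contains $s=1$.

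It remains to construct the three functions for the Robin problem. Choose $A$ with $A^n\det D^2\rho>f$. For large $A'$, the function $A\rho-A'$ satisfies $G<0$, and Lemma 6 turns it into $\underline u$. Next put
$$k=\min(\varphi/\gamma)-\varepsilon,\qquad A''=\max_{\partial\Omega}\frac{\varphi-\gamma k}{\beta\cdot\nu},\qquad \overline u=A''\rho+k .$$
Then $\overline u_\beta+\gamma\overline u\ge\varphi$ and $0<A''\le C(\operatorname{osc}(\varphi/\gamma)+\varepsilon)$. For small $\varepsilon$, the hypothesis on $f$ gives $\det D^2\overline u\le f$. Since $\varphi-\gamma\overline u\ge\varepsilon\gamma>0$ on $\partial\Omega$, a small positive multiple of $\rho$ serves as $v$. ∎

## 5. The $\sigma_2$ equation

We use the following interior estimate. It is due to Li and Wu [LW, Theorem 1.1 and Remarks 1.4, 3.2]; see [I] for right-hand sides that are only Hölder continuous.

> If $u$ is a smooth admissible solution of $\sigma_2(D^2u)=f(x)>0$ in $B_r\subset\mathbb R^n$, then $|D^2u(0)|$ is bounded in terms of $n$, $r$, $\|u\|_{C^1}$, $\|f\|_{C^2}$ and $\inf f$.

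The new step is to reduce the global estimate to this one, with no convexity of $\Omega$ and no condition on $\beta$ beyond obliqueness.

**Proposition 10.** *Suppose that $\partial\Omega$ has positive mean curvature. Let $u$ be a smooth admissible solution of (1.3), where now $\gamma\ge0$. Suppose that $\max u=0$ and that $|u_\beta|\le R$ on $\partial\Omega$. Then $\|u\|_{C^2(\overline\Omega)}\le C$, where $C$ depends only on $\Omega$, $\beta$, $R$, $\inf f$ and the $C^3$ norms of $f,\gamma,\varphi$.*

*Proof.* Divide the boundary condition by $\beta\cdot\nu$, so that $\beta\cdot\nu=1$. Extend $\beta,\gamma,\varphi$ smoothly to $\overline\Omega$. In this section put
$$F=\Delta u\,I-D^2u,\qquad L=F^{ij}\partial_{ij}.$$
The equation reads $|D^2u|^2=(\Delta u)^2-2f$. Hence $F>0$, $\operatorname{tr}F=(n-1)\Delta u$ and $\Delta u\ge c_0$. We also have
$$Lu=2f,\qquad Lu_k=f_k,\qquad Lu_{\xi\xi}\ge-C,\qquad L\rho\ge c_0\Delta u$$
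for constant unit vectors $\xi$. The third relation follows from the concavity of $\sqrt{\sigma_2}$. The fourth follows from $\Delta\rho-|D^2\rho|\ge c_0$.

For every unit vector $e$,
$$|D^2u-\Delta u\,e\otimes e|^2=|D^2u|^2-2\Delta u\,u_{ee}+(\Delta u)^2\le2\Delta u\,F(e,e). \tag{5.1}$$
So $L$ can degenerate in the direction $e$ only if $D^2u$ is nearly a multiple of $e\otimes e$.

Differentiating the boundary condition along a tangent vector $\tau$ gives
$$u_{\beta\tau}=\tau\cdot Z,\qquad Z:=D\varphi-D(\gamma u)-u_kD\beta^k. \tag{5.2}$$

**Step 1: $|Du|\le C\omega$, where $\omega=1+\operatorname{osc}u$.**

Choose a smooth positive definite symmetric matrix field $a$ on $\overline\Omega$ that equals $\beta\otimes\beta+I-\nu\otimes\nu$ on $\partial\Omega$. Then $a\nu=\beta$. Put
$$V=Du-(\varphi-\gamma u)D\rho,\qquad W=V\cdot aV,\qquad \eta(s)=-\tfrac13\log(\omega-s).$$
On the range of $u$ we have $1/(6\omega)\le\eta'\le1/(3\omega)$ and $\eta''=3\eta'^2$.

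Consider a maximum point of $We^{\eta(u)-A\rho}$, with $A$ fixed below. The exponent has bounded oscillation, so it suffices to prove $|Du|\le C\omega$ at this point. We may assume that $|Du|/\omega$ is large there. Then $W$ is comparable to $|Du|^2$.

On $\partial\Omega$ the vector $aV$ is tangent, because $\nu\cdot aV=\beta\cdot V=0$. If the point lay on $\partial\Omega$, (5.2) would give $W_\beta\le CW$, and hence
$$(\log W+\eta(u)-A\rho)_\beta\le C-A.$$
Fix $A>C$. The maximum point is then interior.

At this point $|LV|\le C\Delta u|Du|$. In $LW$, the positive term $2F^{ij}\partial_iV\cdot a\,\partial_jV$ absorbs the terms linear in $DV$. Thus $LW\ge-CW\Delta u$. Also $DW/W=AD\rho-\eta'Du$. Therefore
$$0\ge L(\log W+\eta(u)-A\rho)\ge\eta'^2F(Du,Du)-C\Delta u. \tag{5.3}$$

Put $e=Du/|Du|$ and $y=aV/|aV|$. Then $y\cdot e\ge c_0$. The equation for $DW$ reads
$$2D^2u\,(aV)=-\eta'W\,Du+O(W),$$
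so $u_{ye}<0$ when $|Du|/\omega$ is large. Hence $(\Delta u\,e\otimes e-D^2u)(y,e)\ge c_0\Delta u$. By (5.1), $F(e,e)\ge c_0\Delta u$. Now (5.3) gives $|Du|\le C\omega$.

**Step 2: $\omega\le C$.**

Assume that $\operatorname{osc}u\ge1$. By Step 1, $u/\operatorname{osc}u$ has a uniform Lipschitz bound. So there is a fixed finite family of closed balls $B_j\subset\Omega$ such that $u\le-\frac12\operatorname{osc}u$ on one of them.

Let $h_j$ be harmonic in $\Omega\setminus B_j$, with $h_j=0$ on $\partial B_j$ and $(h_j)_\beta=1$ on $\partial\Omega$. Since $u$ is subharmonic and $u_\beta\le C$, the maximum principle gives
$$u\le-\tfrac12\operatorname{osc}u+Ch_j\qquad\text{in }\overline\Omega\setminus B_j$$
for that ball. At a maximum point of $u$ this yields $\operatorname{osc}u\le C$. Thus $\|u\|_{C^1}\le C$.

**Step 3: reduction to tangential second derivatives.**

Let $M=1+\max\Delta u$. Let $m$ be the maximum of $u_{\tau\tau}$ over unit tangent vectors of $\partial\Omega$. The tangential trace of $D^2u$ equals $F(\nu,\nu)$, so $m>0$. We show that $M\le C(1+m)$, using an estimate for $u_{\beta\beta}$ of the kind found in [MQ, JiT].

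Near the boundary put $e=D\rho/|D\rho|$. Write
$$FD^2u=F(D^2u-\Delta u\,e\otimes e)+\Delta u\,(Fe)\otimes e.$$
By (5.1) and $|Fe|^2\le C\Delta u\,F(e,e)$,
$$|FD^2u|\le C(\Delta u)^{3/2}F(e,e)^{1/2}.$$
So for every $\varepsilon\in(0,1)$, the function $\mathcal G=u_\beta+\gamma u-\varphi$ satisfies
$$L\mathcal G\le C|FD^2u|+C\Delta u\le(\varepsilon M+C)\Delta u+C\varepsilon^{-1}M\,F(D\rho,D\rho).$$

In the collar $\{-1/(4\mu)<\rho<0\}$, the function $\psi=\rho+\mu\rho^2$ satisfies
$$L\psi\ge c_0\Delta u+2\mu F(D\rho,D\rho).$$
Take $\mu=C\varepsilon^{-2}$ and $A=C\varepsilon M+C(\varepsilon)$, with large constants. Then $L(\mathcal G-A\psi)\le0$ in the collar and $\mathcal G-A\psi\ge0$ on its boundary. As in §3.2,
$$u_{\beta\beta}\le C\varepsilon M+C(\varepsilon)\qquad\text{on }\partial\Omega .$$

The vector $\nu-\beta$ is tangent, so (5.2) gives $\Delta u\le u_{\beta\beta}+C(1+m)$ on $\partial\Omega$. Also $L(\Delta u+C|x|^2)\ge0$, so $M\le C+\max_{\partial\Omega}\Delta u$. Choosing $\varepsilon$ small gives $M\le C(1+m)$.

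From now on we may assume that $m$ is large and that $M\le C_2m$ for a fixed constant $C_2$.

**Step 4: reduction to the interior estimate.**

For a constant unit vector $\xi$ define
$$s=\xi\cdot D\rho,\qquad \xi'=\xi-s\beta,\qquad \chi=2s\,\xi'\cdot Z,\qquad g=|\xi'|^2+\Lambda s^2 .$$
The correction $\chi$ is of the type used in [LTU, U98]. Fix
$$\Lambda\ge\max\{\sup|\beta|^2,\ 64\,C_2(C_2+1)\}.$$
Then $g\ge|\xi'|^2+|s\beta|^2\ge\frac12$. On $\{-\delta\le\rho\le0\}\times S^{n-1}$ consider
$$Q(x,\xi)=u_{\xi\xi}-\chi-m\,(g+A\rho-\mu\rho^2).$$
We shall choose $A$ large, then $\mu$ large, and finally $\delta$ so small that $\mu\delta\le1$, $A\delta+\mu\delta^2\le\frac14$, and $|D\rho|\ge\frac12$ in this collar.

On $\partial\Omega$ the vector $\xi'$ is tangent. By (5.2),
$$u_{\xi\xi}-\chi=u_{\xi'\xi'}+s^2u_{\beta\beta}\le mg .$$
So $Q\le0$ on $\partial\Omega$. Equality holds at a pair $(x_0,\tau)$, with $\tau$ tangent, where $u_{\tau\tau}=m$.

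Differentiating the boundary condition twice gives $\beta^ku_{kij}\tau^i\tau^j\le CM$. Hence $Q_\beta(x_0,\tau)\le(C-A)m$. Fix $A>C$. Then $Q$ is positive at some nearby interior point. So it has a positive maximum at some $(x,\xi)$ with $x\notin\partial\Omega$.

At this point $u_{\xi\xi}\ge m(g-\frac14)-C$. For large $m$ it follows that
$$u_{\xi\xi}\ge m/8,\qquad \Lambda s^2\le C_2+1. \tag{5.4}$$
With $e=D\rho/|D\rho|$, the choice of $\Lambda$ gives
$$\Delta u\,(\xi\cdot e)^2\le4C_2m\,s^2\le m/16.$$
Thus $(D^2u-\Delta u\,e\otimes e)(\xi,\xi)\ge m/16$. By (5.1),
$$F(D\rho,D\rho)\ge c_0m .$$

The function $\chi$ is affine in $(u,Du)$, so $|L\chi|\le Cm^2$. Also $|Lg|+|L\rho|\le Cm$. Therefore
$$LQ\ge-Cm^2+2\mu m\big(F(D\rho,D\rho)+\rho L\rho\big)\ge(c_0\mu-C)m^2 .$$
The constants are independent of $\mu$ and $\delta$, because $\mu\delta\le1$. Fix $\mu$ so that the right side is positive.

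The maximum point must then lie on $\{\rho=-\delta\}$, at a fixed distance from $\partial\Omega$. There the interior estimate and (5.4) give $m\le8u_{\xi\xi}\le C$. ∎

**Proof of Theorem 4.** An admissible solution of (1.3) is subharmonic. It attains its maximum at a boundary point, where $u_\beta\ge0$. Hence $u\le\max(\varphi/\gamma)$.

Choose $A$ with $\sigma_2(2AI)>\max f$. Then $u-A|x|^2$ attains its minimum at a boundary point, where $u_\beta\le C$. Together these give
$$|u|\le C\Big(1+\frac1{\min\gamma}\Big), \tag{5.5}$$
with $C$ independent of $\gamma$.

Apply Proposition 10 to $u-\max u$, with $\varphi$ replaced by $\varphi-\gamma\max u$. This bounds $\|u\|_{C^2}$, so the equation is uniformly elliptic. The estimate quoted in §3.5, applied to $\sqrt{\sigma_2}$, and Schauder theory bound all higher derivatives.

Now join $(f,\varphi)$ linearly to the data of the function $|x|^2$. The linearized problem is invertible because $\gamma>0$. The method of continuity gives a solution, and the comparison principle gives uniqueness.

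For the last assertion, let $u^\varepsilon$ solve (1.3) with $\gamma=\varepsilon\in(0,1]$. By (5.5), $\varepsilon u^\varepsilon$ is uniformly bounded. Proposition 10 and the higher estimates therefore hold for $u^\varepsilon-\max u^\varepsilon$, uniformly in $\varepsilon$. Along a sequence $\varepsilon\to0$ these functions converge smoothly, and $-\varepsilon u^\varepsilon$ converges to a constant $c$. The limit is an admissible solution with $u_\beta=\varphi+c$.

Given two such pairs $(c_1,u_1)$ and $(c_2,u_2)$, the difference $W=u_1-u_2$ solves a linear elliptic equation $a^{ij}W_{ij}=0$ with $W_\beta=c_1-c_2$. Its maximum and minimum are attained on $\partial\Omega$, so $c_1=c_2$. Hopf's lemma then shows that $W$ is constant. ∎
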